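\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{exmp}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Two-sided estimates for toric K\"ahler metrics with Ricci curvature bounded below, and the conic limit of the continuity method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that a toric K\"ahler metric with Ricci curvature and volume bounded below and diameter bounded above is uniformly equivalent, in action-angle coordinates, to Guillemin's explicit metric. The constant depends only on these bounds and the dimension, not on the polytope. This determines, up to bi-Lipschitz equivalence, all non-collapsed limits of such metrics, and the K\"ahler--Einstein metrics of toric varieties with arbitrary singularities. On a toric Fano manifold it controls the continuity path uniformly up to the blow-up time. We show that the limit metric is conic along the strata of every codimension, and we find its local models from the moment polytope. This answers questions of C.~Li.
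\end{abstract}

\section{Introduction}

Let $X$ be a Fano manifold of dimension $n$ and let $\omega\in2\pi c_1(X)$ be a K\"ahler form. The continuity method for the K\"ahler--Einstein problem consists of the equations
\begin{equation}
\Ric(\omega_t)=t\omega_t+(1-t)\omega.\tag*{$(*)_t$}
\end{equation}
They are solvable for $t$ less than the greatest Ricci lower bound $R=R(X)$ \cite{Sz}. Suppose that $X$ is toric, with reflexive polytope $P$. If the barycenter $P_c$ is the origin, a K\"ahler--Einstein metric exists \cite{WZ}. Otherwise the path degenerates. Following an example of Shi--Zhu \cite{SZ}, Li identified the equation of the limit.

\begin{prop}[\cite{Li1,Li2}]\label{li}
If $P_c\ne0$, then $R<1$ and $Q=-\frac{R}{1-R}P_c$ lies on $\partial P$. Let $\F$ be the smallest face containing $Q$, and let $\omega$ be the Fubini--Study form defined by the vertices of $P$. Modulo automorphisms, a sequence $\omega_{t_j}$ with $t_j\to R$ converges to a current $\omega_\infty$ with bounded potentials, and
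\[
\Ric(\omega_\infty)=R\,\omega_\infty+(1-R)\ddb\log\sum b_m|s_m|^2 .
\]
Here $m$ runs over the vertices of $\F$, $s_m$ is the corresponding section of $K_X^{-1}$, and $b_m>0$.
\end{prop}

Li predicted cone singularities at general points of the divisors in the base locus of the $s_m$. He left open the behavior along strata of higher codimension, where no candidate for a local model was known even for $Bl_{p,q}\mathbb P^2$ \cite[\S3.3 and Example 2]{Li2}. We settle both questions by means of an a priori estimate that uses nothing about $(*)_t$ except the lower Ricci bound.

Consider any compact toric K\"ahler orbifold. On the open orbit write $z_a=e^{x_a/2+\sqrt{-1}\theta_a}$, so that the K\"ahler form is $\ddb u(x)$. The moment map $y=Du$ has as image the interior $P^\circ$ of a polytope $P=\bigcap_i\{\ell_i\ge0\}$, where $\ell_i(y)=\la\nu_i,y\ra+\text{const}$ and $\nu_i\in\Z^n$. If $v$ is the Legendre transform of $u$, the metric on $P^\circ\times T^n$ is
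\begin{equation}\label{aa}
g=\tfrac12\sum v_{ab}\,dy_ady_b+2\sum v^{ab}\,d\theta_ad\theta_b .
\end{equation}
Guillemin's metric $g_P$ \cite{Gu,Ab,BGL}, a K\"ahler quotient of flat space, is obtained by replacing $D^2v$ by
\[
G_P(y)=\sum_i\frac{\nu_i\otimes\nu_i}{\ell_i(y)} .
\]
This formula makes sense whether or not $P$ is simple. Our main result is the following.

\begin{thm}\label{main}
Given $n,d_0,V_0$ there is a constant $C$ such that every compact toric K\"ahler orbifold of dimension $n$ with
\begin{equation}\label{hyp}
\Ric\ge-g,\qquad \diam\le d_0,\qquad \Vol\ge V_0>0
\end{equation}
satisfies
\begin{equation}\label{est}
C^{-1}G_P\le D^2v\le C\,G_P,\qquad\text{that is,}\qquad C^{-1}g_P\le g\le C\,g_P .
\end{equation}
Up to $GL(n,\Z)$, only finitely many sets of normals $\{\nu_i\}$ occur.
\end{thm}

\begin{cor}\label{cor}
Every Gromov--Hausdorff limit of such orbifolds is bi-Lipschitz to the completion of $g_P$ for a limit polytope $P$. Each of its points has a neighborhood that is bi-Lipschitz to a neighborhood of the vertex in any tangent cone at that point.
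\end{cor}

Since $C$ does not deteriorate when faces of $P$ shrink, the estimate passes to singular varieties. In real variables it reads as follows.

\begin{thm}\label{real}
Let $P\subset\R^n$ be any polytope with rational facet normals. Let $w$ be a convex Lipschitz function on $\R^n$ with $\int e^{-w}=\Vol(P)$, and let $u$ be the convex function whose gradient pushes $e^{-w}dx$ forward to Lebesgue measure on $P$. Then the Legendre transform of $u$ satisfies \eqref{est}, with $C$ depending only on $P$, $\min w$ and the Lipschitz constant.

In particular, taking $w=u$, every K\"ahler--Einstein metric on a toric log Fano variety, as constructed in \cite{BB}, is uniformly equivalent to $g_P$.
\end{thm}

We now return to the continuity method. We write $a\asymp b$ for $C^{-1}b\le a\le Cb$.

\begin{thm}\label{path}
Let $X$ be a toric Fano manifold with $R<1$, and let $\omega$ be any torus invariant reference form.
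\begin{enumerate}
\item[(a)] The metrics $\omega_t$, $0\le t<R$, satisfy \eqref{est} with one constant. For suitable $\sigma_t\in(\C^*)^n$, every sequence $\sigma_{t_j}^*\omega_{t_j}$ with $t_j\to R$ subconverges on the open orbit to a metric $\omega_\infty$. Its completion is the Gromov--Hausdorff limit, and is bi-Lipschitz to the smooth Riemannian manifold $(X,\omega)$.
\item[(b)] On compact subsets of each toric chart $\C^n$, both $\sigma_t^*\omega_t$ and $\omega_\infty$ are uniformly equivalent to $\sum_{i=1}^n\ell_i\,|dz_i/z_i|^2$, where $\ell_i$ is evaluated on the moment map of the metric in question. Near a general point of the divisor $\{z_1=0\}$,
\[
\omega_\infty\asymp|z_1|^{2\beta-2}|dz_1|^2+\sum_{i>1}|dz_i|^2,\qquad \beta=R-(1-R)\min_{m\in\F}\la\nu_1,m\ra .
\]
\item[(c)] At every point, $\omega_\infty$ has a unique tangent cone, and is locally bi-Lipschitz to it. It is the twisted Calabi--Yau cone described in Theorem \ref{model} below.
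\item[(d)] For $\omega_\infty$ put $\tau_i=\log^+(1/\ell_i)$. On compact subsets of the chart,
\[
-\log|z_i|^2=\Phi_i(\tau)+o(|\tau|)\qquad\text{as }|\tau|\to\infty,
\]
where $\Phi$ is computed from $\F$ by the rule in Section \ref{conic}.
\end{enumerate}
\end{thm}

For instance, at the point of $Bl_{p,q}\mathbb P^2$ singled out by Li we obtain
\begin{equation}\label{dp}
\omega_\infty\asymp|z|^{-4/25}\left(\frac{|dz_1|^2}{|z_1|^{8/25}}+\frac{|dz_2|^2}{|z_2|^{8/25}}\right).
\end{equation}

We comment on earlier work. Limits of $(*)_t$ on general Fano manifolds were constructed by Datar--Sz\'ekelyhidi \cite{DS}. Liu--Sz\'ekelyhidi \cite{LS} identified polarized Ricci limit spaces and their tangent cones, up to homeomorphism, with algebraic varieties. A lower Ricci bound does not in general determine the tangent cone; see \cite{CN} and, for K\"ahler cones at infinity, \cite{DZ}. Tangent cones are unique for K\"ahler--Einstein limits \cite{DoS,LWX}, and Karmakar \cite{Ka} extended the uniqueness to limits of conical K\"ahler--Einstein pairs. The metric $\omega_\infty$ is twisted by a linear system, not by a divisor, so it is not of this kind.

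Pointwise information on singular metrics is harder to obtain. It is known along normal crossing divisors by Guenancia--P\u aun \cite{GP}, whose method would also give the displayed formula in (b). It is also known at certain isolated singularities \cite{HS,CS}, and for toric K\"ahler--Einstein metrics with simple polytope \cite{Do,Le}. To our knowledge Theorem \ref{real} is the first two-sided bound that covers all toric singularities, including those that are neither isolated nor quotient singularities. On the real side, see \cite{Kl} for upper bounds on $D^2u$, and \cite{CFT} for boundary regularity of optimal transport.

The proof of Theorem \ref{main} is short. The matrix $D^2u$ is the flat metric of a torus orbit. We bound it from above with the heat flow. We bound it from below by combining Anderson's lemma on short loops \cite{An} with Minkowski's theorem on successive minima. The torus symmetry is essential, and we do not treat non-invariant metrics. We also do not claim that the error in (d) is bounded.

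\section{Consequences of estimates of Li--Yau and Anderson}\label{prelim}

In this section $X$ is a toric K\"ahler orbifold satisfying \eqref{hyp}, and constants depend only on $n,d_0,V_0$. We use the Li--Yau estimates, volume comparison and the segment inequality. They hold on compact orbifolds with the usual proofs, because the maximum principle applies in orbifold charts and the regular part is geodesically convex \cite{Bo}.

The normal $\nu_i$ is scaled so that, in an orbifold chart, it generates the rotation of weight one about the divisor $D_i$ \cite{Ab}. Then $\ell_i$ is a smooth function on $X$ with zero set $D_i$, and $\Delta\ell_i=2$ on $D_i$. The volume form is $dy\,d\theta$. Put $w=-\log\det D^2u$. The Ricci form is $\ddb w$, so $u+w$ is convex. From \eqref{aa},
\begin{equation}\label{formulas}
|\nabla\ell_i|^2=2D^2u(\nu_i,\nu_i),\qquad \Delta\ell_i=2u^{ab}\partial_{\nu_i}u_{ab}=-2\la\nu_i,Dw\ra .
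\end{equation}

\begin{lem}\label{finite}
We have $\ell_i\le C$ and $|\Delta\ell_i|\le C$. There are finitely many possibilities for $\{\nu_i\}$ modulo $GL(n,\Z)$.
\end{lem}

\begin{proof}
The function $\ell_i-\frac12\Delta\ell_i$ equals $\partial_{\nu_i}(u+w)$ up to a constant, so it is nondecreasing along each line $x+s\nu_i$. As $s\to-\infty$ the line tends to $D_i$, where the function is $-1$. Hence
\begin{equation}\label{super}
\Delta\ell_i\le2(1+\ell_i).
\end{equation}
For $f=1+\ell_i$ this gives $e^{2\Delta}f\le e^4f$, and the right side is $e^4$ on $D_i$. By the Li--Yau Harnack inequality \cite{LY}, $e^{\Delta}f\le C$ on $X$. So the mean of $\ell_i$, which is $\ell_i(P_c)$, is bounded. A nonnegative affine function on a convex body is at most $n+1$ times its value at the barycenter. Thus $\ell_i\le C$.

Any $n$ of the functions $\ell_i$ map $P$ into $[0,C]^n$, and $(2\pi)^n\Vol(P)\ge V_0$. Hence all the integers $\det(\nu_{i_1},\dots,\nu_{i_n})$ are bounded. So $n$ independent normals span a sublattice of bounded index, and Cramer's rule leaves finitely many choices for the other normals.

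Finally, $-\nu_i$ is a nonnegative combination of normals with bounded coefficients. Since $\Delta\ell_i$ depends linearly on $\nu_i$, the upper bounds \eqref{super} imply lower bounds.
\end{proof}

\begin{lem}\label{grad}
We have $|\nabla\ell_i|^2\le C\ell_i$. More generally, on a compact orbifold with $\Ric\ge-g$, if $0\le f\le K$ and $|\Delta f|\le K$, then $|\nabla f|^2\le C(n)Kf$.
\end{lem}

\begin{proof}
Fix $q$ with $f(q)>0$, and put $t=f(q)/K\le1$ and $h=e^{t\Delta}f$. Then $|\partial_th|\le K$ and $h(q)\le2f(q)$. The Li--Yau gradient estimate gives
\[
|\nabla h|^2\le2h\,\partial_th+Ch^2/t\le CKf\qquad\text{at }q .
\]
For $s\le1$ we have $|\nabla e^{s\Delta}\phi|\le Cs^{-1/2}\sup|\phi|$ \cite[Theorem 4.7.2]{BaGL}. Since $h-f=\int_0^te^{s\Delta}\Delta f\,ds$, it follows that $|\nabla(h-f)|^2\le CK^2t=CKf(q)$.
\end{proof}

The next lemma is Anderson's argument \cite{An}.

\begin{lem}\label{loop}
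There is $\epsilon>0$ with the following property. If $s\le1$ and $\phi:B(q,s)\to\C^*$ is continuous, then $\phi$ has winding number zero along every loop at $q$ of length at most $\epsilon s$.
\end{lem}

\begin{proof}
Pull back $\exp:\C\to\C^*$ by $\phi$ to get a cover of the ball, and lift $q$ to $\tilde q$. Lifting minimal geodesics gives a measurable lift $\Omega\subset B(\tilde q,s/4)$ of $B(q,s/4)$. By Bishop--Gromov and \eqref{hyp}, $\Vol(\Omega)\ge cs^{2n}$.

A loop with nonzero winding number gives a deck transformation $\gamma$ of infinite order with $d(\tilde q,\gamma\tilde q)\le\epsilon s$. The sets $\gamma^k\Omega$, $0\le k\le1/(4\epsilon)$, are disjoint and lie in the relatively compact ball $B(\tilde q,s/2)$. That ball has volume at most $Cs^{2n}$, which is impossible for small $\epsilon$.
\end{proof}

\section{Discussion of the limit metric}

In this section we assume Theorem \ref{main} and the convergence statement in Lemma \ref{gh}. Both are proved independently in Section \ref{proofs}.

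\subsection{Equation for the limit metric}

We say that a convex function $\psi$ has \emph{exponential type} if
\[
\psi(x)=\log H\big((e^{\la m,x\ra})_{m\in A}\big),
\]
where $A\subset\R^n$ is finite and $H$ is smooth, positive and homogeneous of degree one on $\R^A_{\ge0}\setminus\{0\}$. For a face $F$ of $\conv A$, possibly the whole polytope, define $\psi_F$ by setting the arguments with $m\notin F$ equal to zero.

An invariant smooth function on a toric manifold is a smooth function of the Fubini--Study moment map. So the potential $\psi$ of any invariant reference form $\omega$ has exponential type, with $\conv A=P$. The following lemma is a form of an observation in \cite{Li2}.

\begin{lem}\label{face}
For any sequence $x_j$ there are a subsequence, a face $F$ and a point $a\in\R^n$ with the following properties.
\begin{enumerate}
\item[(i)] A point $m\in\conv A$ lies in $F$ if and only if $\delta_j(m)=\max_A\la\cdot,x_j\ra-\la m,x_j\ra$ is bounded. For $m,\tilde m\in F$ we have $\la m-\tilde m,x_j\ra\to\la m-\tilde m,a\ra$.
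\item[(ii)] $\psi(x_j+\cdot)-\psi(x_j)\to\psi_F(a+\cdot)-\psi_F(a)$ in $C^\infty_{loc}$.
\end{enumerate}
The mean of $D\psi_F$ against any positive probability density lies in the relative interior of $F$.
\end{lem}

\begin{proof}
Arrange that $\delta_j(m)$ converges in $[0,\infty]$ for each $m\in A$. The $\delta_j$ are nonnegative and affine on $\conv A$, so the set where they are bounded is a face. On it they converge to an affine function. This gives (i), and (ii) follows by homogeneity of $H$. Since $\psi_F-\max_{m\in F}\la m,\cdot\ra$ is bounded, the image of $D\psi_F$ has closure $F$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{path}(a)]
For $t\ge R/2$, Myers' theorem gives \eqref{hyp}. For $t\le R/2$ the metrics form a compact smooth family. So \eqref{est} holds uniformly.

Let $u_t,v_t$ be the potentials of $\omega_t$. Let $\sigma_t$ be the translation by $x_t=Dv_t(0)$, and put $U_t=u_t(x_t+\cdot)-u_t(x_t)$. The Legendre transform of $U_t$ vanishes to first order at $0$. Integrating \eqref{est} along rays shows that it is uniformly bounded on $P$. Hence
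\begin{equation}\label{c0}
|U_t-\psi|\le C .
\end{equation}
The equation $(*)_t$ becomes
\[
\log\det D^2U_t=-tU_t-(1-t)\big(\psi(x_t+\cdot)-\psi(x_t)\big)+c_t ,
\]
and evaluation at $0$ bounds $c_t$. As $D^2U_t\le C$, the equation is locally uniformly elliptic. By interior regularity \cite{Ca} and Lemma \ref{face}, a subsequence converges smoothly to a solution of
\begin{equation}\label{limit}
\det D^2U=e^{-w},\qquad w=RU+(1-R)\psi_F(a+\cdot)+\text{const}.
\end{equation}
By \eqref{c0}, $DU$ maps onto $P^\circ$. As in \cite{WZ,Li1}, the identity $\int Dw\,e^{-w}=0$ says that the mean of $D\psi_F(a+\cdot)$ is $Q$. Therefore $F=\F$. Put $\omega_\infty=\ddb U$. It inherits \eqref{est}, and Lemma \ref{gh} identifies its completion with the Gromov--Hausdorff limit.
\end{proof}

\subsection{Change to holomorphic coordinates}

\begin{proof}[Proof of Theorem \ref{path}(b)]
We first show that $\ell_i(DU_t)$ is bounded below on each compact subset of $X\setminus D_i$. On such a set $\ell_i(D\psi)\ge c>0$. By \eqref{c0} and the convexity of $\psi$,
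\[
\int_0^S\ell_i\big(DU_t(x+s\nu_i)\big)\,ds\ge cS-C .
\]
By \eqref{formulas} and Lemma \ref{grad}, the integrand is at most $e^{Cs}\ell_i(DU_t(x))$. One large value of $S$ gives the claim.

In a toric chart, $\nu_1,\dots,\nu_n$ are the standard basis, and the other $\ell_i$ are bounded below on compact sets. Thus $G_P\asymp\mathrm{diag}(1/\ell_i)$ and $D^2U_t\asymp\mathrm{diag}(\ell_i)$. This is the first assertion. Near a general point of $D_1$ we have $\ell_i\asymp1$ for $i>1$. So in the limit $\ell_1\asymp\det D^2U\asymp|z_1|^{2\beta}$, by \eqref{c0} and \eqref{limit}.
\end{proof}

\subsection{The conic behavior along all strata}\label{conic}

We treat \eqref{limit} and singular K\"ahler--Einstein metrics together. Let $P,u,w$ be as in Theorem \ref{real}, and assume that
\begin{equation}\label{twist}
w=\lambda u+\kappa\psi,\qquad\lambda\ge0,\quad\kappa>0,\quad\psi\text{ of exponential type}.
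\end{equation}
For \eqref{limit} we have $\lambda=R$, $\kappa=1-R$ and $\conv A=\F$. For a K\"ahler--Einstein metric we have $\lambda=1$ and $A=\{0\}$.

Let $\bar y$ lie in the relative interior of a face of codimension $k\ge1$. Choose integral coordinates $x=(x',x'')\in\R^k\times\R^{n-k}$ such that the normals of the facets through $\bar y$ span $\R^k\times0$. Split $y$ and $\theta$ accordingly. Near $\bar y$ the polytope is $\bar y+\Gamma\times\R^{n-k}$, for a pointed cone $\Gamma$. Put
\[
V(\xi)=\int_\Gamma e^{-\la\xi,y'\ra}dy',\qquad N_F=\{-(\lambda\bar y+\kappa m)':m\in F\},\qquad N=N_{\conv A}.
\]
The function $\log V$ is strictly convex on the interior of the dual cone of $\Gamma$.

\begin{thm}\label{model}
The function $\log V(\xi)+\max_{\gamma\in N}\la\gamma,\xi\ra$ has a unique minimizer $\xi$, and $\gamma^*=-D\log V(\xi)$ lies in $N$. Let $F^*\subset\conv A$ be the preimage of the smallest face of $N$ containing $\gamma^*$. Let $\bar x''$ be the limit of $x''$ as $y\to\bar y$. Then the equations
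\begin{equation}\label{coneeq}
\det D^2u_Y=e^{-\lambda\la\bar y',x'\ra-\kappa\psi_{F^*}(x',\bar x'')},\qquad u_Y(x'+s\xi)=e^su_Y(x')
\end{equation}
have a solution on $\R^k$ with gradient image $\Gamma^\circ$ whose Legendre transform has Hessian $\asymp G_\Gamma$. Such a solution is unique up to translation, and it defines a K\"ahler cone $Y$.

Pull back $r^{-2}g$ by $(y,\theta)\mapsto(\bar y+(r^2y',ry''),\theta',r\theta'')$. As $r\to0$, these metrics converge smoothly on the open orbit to $Y\times\C^{n-k}$.
\end{thm}

For $\omega_\infty$, and for K\"ahler--Einstein metrics on $\mathbb Q$-Fano toric varieties, the proof also gives pointed Gromov--Hausdorff convergence. Together with Corollary \ref{cor}, this proves Theorem \ref{path}(c). The volume density of the cone is $V(\xi)$.

For $\omega_\infty$, at a general point of $D_1\cap\dots\cap D_k$, we have $V=1/(\xi_1\cdots\xi_k)$ and
\begin{equation}\label{N}
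N=\big\{\big(R-(1-R)\la\nu_i,m\ra\big)_{i\le k}:m\in\F\big\}.
\end{equation}
Thus $\gamma^*$ \emph{is the point of $N\cap\R^k_{>0}$ where $\gamma_1\cdots\gamma_k$ is largest}. This maximum is the volume density, and $z_i$ has degree $\xi_i=1/\gamma_i^*$ on the cone.

The map $\Phi$ of Theorem \ref{path}(d) is obtained by iterating this rule. Take $k=n$ in \eqref{N}, and let $N(\eta)$ be the face of $N$ on which $\la\cdot,\eta\ra$ is largest. Given $\tau\in\R^n_{\ge0}$, consider a path $\eta(s)$ with finitely many linear pieces and $\eta(0)=0$, whose right derivative obeys the following rule.
\begin{quote}
At time $s$ put $I=\{i:\tau_i>s\}$. Let $\gamma$ maximize $\prod_{i\in I}\gamma_i$ among the points of $N(\eta(s))$ at which these factors are positive. Then $\dot\eta_i=1/\gamma_i$ for $i\in I$, and $\dot\eta_i=0$ for $i\notin I$.
\end{quote}
The rule determines the right derivative, so there is at most one such path. We show in Section \ref{trop} that it exists. Its endpoint is $\Phi(\tau)$.

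\section{Proof of Theorems \ref{main} and \ref{real}}\label{proofs}

\subsection{The two-sided estimate}

\begin{proof}[Proof of Theorem \ref{main}]
The finiteness statement is in Lemma \ref{finite}. Fix a point $q$ of the open orbit and put $B=D^2u(q)$.

We renumber the facets. Having chosen $\nu_1,\dots,\nu_{k-1}$, with span $E_{k-1}$, choose $\nu_k\notin E_{k-1}$ with $a_k=\ell_k(q)$ as small as possible. Then $a_1\le\dots\le a_n\le C$, and
\begin{equation}\label{greedy}
\nu_i\notin E_{k-1}\ \Longrightarrow\ \ell_i(q)\ge a_k .
\end{equation}
Put $e_k=\nu_k/\sqrt{a_k}$. By \eqref{formulas} and Lemma \ref{grad},
\begin{equation}\label{upper}
B(e_k,e_k)\le C .
\end{equation}

We claim that
\begin{equation}\label{lower}
B(\zeta,\zeta)\ge c\,a_k\qquad\text{for all }\zeta\in\Z^n\setminus E_{k-1}.
\end{equation}
Choose an integral covector $m$ that vanishes on $E_{k-1}$ and has $\la m,\zeta\ra\ne0$. The zeros and poles of the monomial $z^m$ lie on divisors $D_i$ with $\nu_i\notin E_{k-1}$. The functions $\sqrt{\ell_i}$ are uniformly Lipschitz by Lemma \ref{grad}. So, by \eqref{greedy}, these divisors do not meet the ball $B(q,\delta\sqrt{a_k})$, for a uniform small $\delta>0$. The circle orbit through $q$ generated by $\zeta$ has length $2\pi\sqrt{2B(\zeta,\zeta)}$, and $z^m$ has winding number $\la m,\zeta\ra\neq0$ along it. Lemma \ref{loop} now gives \eqref{lower}.

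Among any $k$ independent lattice vectors, one lies outside $E_{k-1}$. So the successive minima of $\Z^n$ for the norm $\sqrt B$ satisfy $\lambda_k^2\ge ca_k$. Minkowski's second theorem gives
\[
\det B\ge c\,\lambda_1^2\cdots\lambda_n^2\ge c\,a_1\cdots a_n .
\]
Since $|\det(\nu_1,\dots,\nu_n)|\ge1$, the positive matrix $(B(e_j,e_k))$ has determinant at least $c$. By \eqref{upper} it has bounded trace. So it is comparable to the identity, and
\[
D^2v=B^{-1}\asymp\sum_{k=1}^ne_k\otimes e_k .
\]

This sum is at most $G_P$. Conversely, a normal $\nu_i\in E_k\setminus E_{k-1}$ is a combination of $\nu_1,\dots,\nu_k$ with bounded coefficients. By \eqref{greedy}, $\nu_i/\sqrt{\ell_i(q)}$ is then a combination of $e_1,\dots,e_k$ with bounded coefficients. The number of facets is bounded, so $G_P\le C\sum e_k\otimes e_k$.
\end{proof}

\begin{rem}
The diameter bound is needed even for a fixed polytope. Long thin convex surfaces of revolution of fixed area violate \eqref{est}.
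\end{rem}

\subsection{Gromov--Hausdorff limits}

\begin{lem}\label{gh}
Let $X_j$ satisfy \eqref{hyp}, with fixed normals and $P_j\to P$. Modulo affine functions, $v_j$ subconverges in $C^2_{loc}(P^\circ)$ to a function $v$. Along this subsequence $X_j$ converges, in the measured Gromov--Hausdorff sense, to the completion of the metric \eqref{aa} with the measure $dy\,d\theta$.
\end{lem}

\begin{proof}
We have $\log\det D^2v_j=w_j(Dv_j)$, and the $w_j$ are uniformly Lipschitz by \eqref{formulas} and Lemma \ref{finite}. So \eqref{est} and the interior $C^{2,\alpha}$ estimate \cite{Ca} give the first assertion. Let $d$ be the length metric of the limit on $P^\circ\times T^n$. Clearly $\limsup d_j\le d$.

We must exclude shortcuts near the divisors. The set $\{\min_i\ell_i<2\delta\}\subset X_j$ has volume $O(\delta)$. By Lemma \ref{grad}, the function $\chi=\sum_i(1-\ell_i/2\delta)^+$ satisfies $\int_{X_j}|\nabla\chi|\le C\sqrt\delta$. Fix two small balls in the open orbit, and apply the segment inequality \cite{CC}. For small $\delta$, independent of $j$, some minimal geodesic of $X_j$ joins the two balls and has $\int|\nabla\chi|<1/2$ along it. This geodesic stays in $\{\min\ell_i\ge\delta\}$, where the metrics converge uniformly. Shrinking the balls gives $\liminf d_j\ge d$.

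Finally, by Bishop--Gromov, the set $\{\min\ell_i\ge\delta\}$ is $C\delta^{1/2n}$-dense in $X_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{finite} we may assume the hypotheses of Lemma \ref{gh}. Some inequalities $\ell\ge0$ may become redundant in the limit. Then $\ell=c_0+\sum c_i\ell_i$ with nonnegative coefficients, and Cauchy--Schwarz gives $\nu\otimes\nu/\ell\le\sum c_i\,\nu_i\otimes\nu_i/\ell_i$. Hence $D^2v\asymp G_P$, which proves the first statement.

In the notation of Section \ref{conic}, $G_P\asymp G_\Gamma\oplus I$ near $\bar y$. The metric defined by $G_\Gamma\oplus I$ is isometric to all its rescalings. So it is bi-Lipschitz to every tangent cone at a point over $\bar y$.
\end{proof}

\subsection{Singular toric varieties}\label{sing}

\begin{proof}[Proof of Theorem \ref{real}]
Translate so that $w$ is smallest at $0$. The normal fan of $P$ is rational, so it is also the normal fan of a rational polytope $\hat P$. After translating and dilating, we may assume that $\hat P$ contains a ball about $0$ that contains the image of $Dw$. Rescale the normals so that $\hat P=\bigcap\{\la\nu_i,\cdot\ra\ge-1\}$. This changes $G_P$ by a bounded factor. Let $\Lambda$ be the lattice generated by $\Z^n$ and the $\nu_i$. We work with the torus $\R^n/2\pi\Lambda$.

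Generic small changes of the constant terms of the $\ell_i$ give simple polytopes $P_j\to P$ with the same normals. Their fans refine that of $P$. They define toric orbifolds $X_j$ with K\"ahler classes \cite{Ab}.

The function $w$ is a supremum of affine functions with slopes in $\hat P$. So it is a locally uniform limit of functions
\[
w_j=\frac1{p_j}\log\sum_{m\in p_j\hat P\cap\Lambda^*}b_{m,j}\,e^{\la m,x\ra},\qquad b_{m,j}>0,
\]
where $p_j$ is an integer and $p_j\hat P$ has its vertices in $\Lambda^*$. By convexity $w_j\ge c|x|-C$ for large $j$. Adding constants that tend to zero, we may therefore assume that $\int e^{-w_j}=\Vol(P_j)$.

In an orbifold chart with coordinates $\zeta_i$ at a vertex of $P_j$, the density of $e^{-w_j}dx\,d\theta$ is a constant times
\[
\Big(\sum_mb_{m,j}\prod_i|\zeta_i|^{2(\la m,\nu_i\ra+p_j)}\Big)^{-1/p_j}.
\]
The exponents are nonnegative even integers. Because the fan refines that of $\hat P$, they all vanish for some vertex $m$. So this is a smooth positive volume form. Yau's theorem \cite{Y}, in its orbifold form, gives an invariant K\"ahler metric on $X_j$ with $\det D^2u_j=e^{-w_j}$. It has $\Ric\ge0$.

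We next bound the diameter. Since $Dw_j\in\hat P$, the second part of Lemma \ref{grad} applies to each $\ell_i$. So the torus orbits have bounded diameter. The segment from $0$ to $x$ has squared length at most $\frac12\la x,Du_j(x)-Du_j(0)\ra$. Hence the set $\{|x|\le1\}$ lies in a ball $B(q,C)$, and its volume is at least $c$. When $\Ric\ge0$ and there is a point at distance $\rho\ge2C$ from $q$, Bishop--Gromov centered at that point gives $\Vol(X_j)\ge c(n)(\rho/C)\Vol B(q,C)$. So $\rho$ is bounded.

Theorem \ref{main} now applies to the $X_j$. Modulo constants, a subsequence of $u_j$ converges to a convex function whose gradient pushes $e^{-w}dx$ to Lebesgue measure on $P$. By uniqueness \cite{Mc} this function is $u$. Lemma \ref{gh} passes \eqref{est} to the limit.
\end{proof}

Let $Z$ be the completion of the metric \eqref{aa}, with the lattice $\Lambda$ used above. It is a non-collapsed limit of orbifolds with $\Ric\ge0$, and hence an $\mathrm{RCD}(0,2n)$ space \cite{GKMS}. For $\omega_\infty$, and for K\"ahler--Einstein metrics on $\mathbb Q$-Fano varieties, $Dw$ takes values in the anticanonical polytope $P$. In these cases the construction works with $\hat P=P$ and $\Lambda=\Z^n$, so $Z$ is the completion of the original metric.

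\begin{rem}
For a convex function $w$ on $\R^n$, the Lipschitz condition is also necessary. Indeed \eqref{est} gives $w(Dv)\le C+n\log(1/\min\ell_i)\le C(1+|Dv|)$, and a convex function of linear growth is Lipschitz.
\end{rem}

\section{Proof of Theorem \ref{model} and completion of Theorem \ref{path}}

We keep the notation of Sections \ref{conic} and \ref{sing}. By \eqref{twist} and elliptic regularity, $u$ is smooth. The assertions of Theorem \ref{model} do not depend on the lattice, so we may work on $Z$. With a view to Theorem \ref{path}(d), we let $\bar y$ move in the relative interior of its face.

\subsection{Rescaled limits}

Call a facet \emph{inactive} if it does not contain the face. Define a number $\rho>0$ and a positive symmetric matrix $L$ by
\[
\rho^2=\min_{\text{inactive}}\ell_i(\bar y),\qquad L^{-2}=\sum_{\text{inactive}}\frac{\nu_i''\otimes\nu_i''}{\ell_i(\bar y)} .
\]
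Then $\|L\|\le C$ and $\|L^{-1}\|\le C/\rho$. Fix $e\in\Gamma^\circ$. For $r\ll\rho$ put $x(r)=Dv(\bar y+(r^2e,0))$ and
\[
\tilde v(y)=r^{-2}v\big(\bar y+(r^2y',rLy'')\big)-\text{(an affine function)},
\]
normalized to vanish to first order at $(e,0)$. This is the potential of $r^{-2}g$, with angular coordinates $\theta'$ and $\tilde\theta''=r^{-1}L\theta''$.

As $r/\rho\to0$, the rescaling of $G_P$ tends to $G_\Gamma\oplus I$. So on bounded sets
\begin{equation}\label{resc}
D^2\tilde v\asymp G_\Gamma\oplus I .
\end{equation}
With $\zeta=(D_{y'}\tilde v,\,rL^{-1}D_{y''}\tilde v)$, the equation becomes
\begin{equation}\label{resceq}
\begin{split}
\log\det D^2\tilde v={}&c_r+\lambda r^2\big(\la y,D\tilde v\ra-\tilde v\big)+\lambda\la\bar y,\zeta\ra\\
&+\kappa\big(\psi(x(r)+\zeta)-\psi(x(r))\big),
\end{split}
\end{equation}
and evaluation at $(e,0)$ bounds $c_r$.

Let $p\in Z$ be the point over $\bar y$ with $\theta''=0$. On bounded sets, \eqref{resc} gives
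\begin{equation}\label{dist}
r^{-1}d(p,\cdot)\asymp|y'|^{1/2}+|y''|+|\tilde\theta''| .
\end{equation}
For the lower bound, note that the three terms on the right are Lipschitz. For the upper bound, first move $y'$ in the direction $e$ into the middle of the cone.

We use two kinds of bounded monotone functions of the radius $s\le c\rho$. The first is the volume ratio $s^{-2n}\Vol B(p,s)$. The second is
\[
M_m(s)=\sup_{B(p,s)}D^2v(m,m),\qquad m=(0,Lb),
\]
where the supremum is taken over the open orbit, and $b$ runs through the sums of two coordinate vectors of $\R^{n-k}$, not necessarily distinct. We call a sequence $(\bar y_j,r_j)$ \emph{stationary} if $r_j/\rho_j\to0$ and, for each $K$, the variations of these functions on $[r_j/K,Kr_j]$ tend to zero. If $\bar y$ is fixed, every sequence $r_j\to0$ is stationary.

\begin{prop}\label{stat}
Along a subsequence of any stationary sequence, $\tilde v$ converges in $C^\infty_{loc}$ to $v_Y(y')+q(y'')$, where $q$ is a quadratic form determined by the limits of the $M_m(r_j)$. Let $F$ and $a$ be given by Lemma \ref{face} for the points $x(r_j)$. After adding a constant, the Legendre transform $u_Y$ of $v_Y$ satisfies
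\[
\det D^2u_Y=e^{-w_Y},\qquad u_Y(x'+s\xi)=e^su_Y(x'),
\]
where $w_Y=\lambda\la\bar y',x'\ra+\kappa\psi_F(a+(x',0))+\mathrm{const}$ and $\xi=D^2v_Y(e)e$.

Moreover $-D\log V(\xi)$ lies in the relative interior of $N_F$, and $\xi$ is the minimizer of $\log V+\max_{\gamma\in N_F}\la\gamma,\cdot\ra$. In particular $\xi$ belongs to a finite set $\Xi$ depending only on the face.
\end{prop}

\begin{proof}
By \eqref{resc}, \eqref{resceq} and Lemma \ref{face}, $\tilde v$ subconverges smoothly to a function $v_\infty$ on $\Gamma^\circ\times\R^{n-k}$ with $\log\det D^2v_\infty=w_Y(D_{y'}v_\infty)$.

\emph{Splitting.} The function $\la m,x\ra$ is harmonic on the open orbit, and $f=D^2v(m,m)=\frac12|\nabla\la m,x\ra|^2$. By Bochner's formula $f$ is subharmonic there. It is bounded on $B(p,c\rho)$. Logarithmic cutoffs of the $\ell_i$ have arbitrarily small energy, since $|\nabla\ell_i|^2\le C\ell_i$. So the complement of the open orbit has zero capacity, and $f$ is subharmonic across it. Moser's weak Harnack inequality on $Z$ (see \cite{Bj}) gives, for some $\alpha>0$,
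\[
\frac1{\Vol B(p,s)}\int_{B(p,s)}\big(M_m(2s)-f\big)^\alpha\le C\big(M_m(2s)-M_m(s)\big)^\alpha .
\]
Take $s=Kr_j$. It follows that $D^2_{y''}v_\infty$ is constant and is determined by the limits of the $M_m(r_j)$. Hence
\[
v_\infty=q(y'')+\la h(y'),y''\ra+v_Y(y').
\]
Convexity in $y'$ for every $y''$ forces $h$ to be affine. By \eqref{resc}, $|Dh(se)|\le Cs^{-1/2}$ for all $s>0$. So $h$ is constant, and it vanishes by our normalization.

\emph{Cone structure.} The spaces $(Z,r_j^{-1}d,p_j)$ converge to the completion of the metric defined by $v_\infty$. To see this, replace $Z$ by sufficiently close orbifolds from Section \ref{sing}, and apply the proof of Lemma \ref{gh} on bounded balls. That proof uses $|\nabla\ell_i|^2\le C\ell_i$, which is scale invariant, and the volume bound for $\{\min\ell_i<2\delta\}$, which holds on bounded balls by \eqref{dist}.

The limit has constant volume ratio at the base point, so it is a metric cone \cite{CC,DG}. Let $\phi$ be half the squared distance from the base point on the factor $Y$ defined by $v_Y$. On the open orbit $\phi$ has second derivative $1$ along every unit speed geodesic. So it is smooth, with $\nabla^2\phi=g$.

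The vector field $\nabla\phi=2\sum\partial_{y_a}\phi\,\partial_{x_a}$ is therefore real holomorphic. Its coefficients are real and torus invariant, hence constant. By \eqref{dist}, $\phi=\la\xi,y'\ra$ with $\xi$ in the interior of the dual cone.

By \eqref{resc}, $Dv_Y$ maps onto $\R^k$. Since $\phi$ and $u_Y$ are both K\"ahler potentials, their difference is affine in $x'$. Differentiating gives $D^2u_Y\,\xi=y'+\text{const}$. The left side is $O(|y'|)$ by \eqref{resc}, so the constant is zero. We may thus take $u_Y=\phi=\la\xi,Du_Y\ra$. This is the asserted homogeneity, and $D^2v_Y(e)e=\xi$.

\emph{The vector $\xi$.} The homogeneity gives $w_Y(x'+s\xi)=w_Y(x')-ks$. The image of $-Dw_Y$ has closure $N_F$, so $\la\cdot,\xi\ra$ is constant on $N_F$. The map $Du_Y$ pushes $e^{-u_Y-w_Y}dx'$ forward to $e^{-\la\xi,y'\ra}dy'$. So the identity $\int D(u_Y+w_Y)e^{-u_Y-w_Y}=0$ reads
\[
-D\log V(\xi)=\frac1{V(\xi)}\int(-Dw_Y)\,e^{-u_Y-w_Y}dx' .
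\]
As in Lemma \ref{face}, the right side lies in the relative interior of $N_F$. It is therefore a subgradient of $\max_{\gamma\in N_F}\la\gamma,\cdot\ra$ at $\xi$. This is the condition for $\xi$ to be the minimizer.
\end{proof}

\subsection{Uniqueness of the local model}

\begin{proof}[Proof of Theorem \ref{model}]
Fix $\bar y$. By \eqref{est}, $x''$ is Lipschitz near $p$, so the limit $\bar x''$ exists. The form $q$ in Proposition \ref{stat} does not depend on the subsequence.

We have $dx'(r)/d\log r^2=D^2_{y'}\tilde v(e,0)e$. The set of limit points of this bounded continuous function as $r\to0$ is connected, and it is contained in $\Xi$. So it is a single point $\xi$; compare the rigidity argument of \cite{DoS}. Thus
\[
x'(r)=(\xi+o(1))\log r^2,\qquad x''(r)\to\bar x'' .
\]

Consider any subsequence as in Proposition \ref{stat}. Since $x''(r)$ converges, Lemma \ref{face}(i) shows that $N_F$ is a face of $N$, that $F$ is its full preimage, and that we may take $a''=\bar x''$. By the expansion of $x'(r)$, the points of $N_F$ maximize $\la\cdot,\xi\ra$ on $N$. Since $\gamma^*=-D\log V(\xi)$ lies in $N_F$, the vector $\xi$ minimizes $\log V+\max_{\gamma\in N}\la\gamma,\cdot\ra$. Since $\gamma^*$ lies in the relative interior of $N_F$, we have $F=F^*$.

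After translating by $a'$, and then along $\xi$ to remove the constant, every limit solves \eqref{coneeq}. It remains to show that two solutions $u_0,u_1$ differ by a translation. We adapt the argument of \cite{BB} to cones.

Write $e^{-w_Y}$ for the right side of the first equation in \eqref{coneeq}. The difference $h=v_1-v_0$ of the Legendre transforms is homogeneous of degree one. By the Hessian bounds, $|h|\le C\la\xi,y'\ra$. For $0\le s\le1$ let $u_s$ be the Legendre transform of $v_0+sh$. It is jointly convex in $(s,x')$ and has the same homogeneity as $u_0$. Also $\partial_su_s=-h(Du_s)$, so $|\partial_su_s|\le Cu_s$.

By Pr\'ekopa's theorem, $\mathcal L(s)=-\log\int e^{-u_s-w_Y}$ is convex. Using the equation at $s=0$ and $s=1$ gives
\[
\mathcal L(0)=\mathcal L(1)=-\log V(\xi),\qquad
\mathcal L'(0)=\mathcal L'(1)=-\frac1{V(\xi)}\int_\Gamma h\,e^{-\la\xi,y'\ra}dy' .
\]
So $\mathcal L$ is constant. By the equality case of the Pr\'ekopa--Leindler inequality \cite{Du}, $u_1+w_Y$ is the translate of $u_0+w_Y$ by some vector $b$. Since $w_Y$ is Lipschitz, $u_1-u_0(\cdot+b)$ is bounded. Being homogeneous, it is zero.
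\end{proof}

\subsection{Proof of Theorem \ref{path}(d)}\label{trop}

Use the coordinates $y_i=\ell_i$, $i\le n$. Take points of the open orbit in a compact subset of the chart, with moment coordinates $y^j$, such that $S_j=|\tau^j|\to\infty$ and $\tau^j/S_j\to\tau$. For a small fixed $\delta>0$ consider the paths
\[
y^j_i(s)=\max(y^j_i,\delta e^{-S_js}),\qquad \eta^j(s)=-S_j^{-1}Dv(y^j(s)),\qquad s\ge0 .
\]
The other $\ell_i$ are bounded below along these paths. So $|v_{ab}|\le C(y_ay_b)^{-1/2}$, which gives
\[
|\dot\eta^j_i|\le C\big(\delta e^{-S_js}/y_i^j(s)\big)^{1/2}.
\]
Hence $\eta^j$ subconverges uniformly to a path $\eta$ with $\eta(0)=0$, and $\eta_i$ is constant for $s\ge\tau_i$.

Consider an open interval on which $I=\{i:\tau_i>s\}$ is constant and nonempty. Let $\bar y_j$ be obtained from $y^j$ by setting the coordinates in $I$ equal to zero. Take $e=(1,\dots,1)$ and $r^2=\delta e^{-S_js}$. On compact subintervals, for large $j$, we have $\dot\eta^j_I=D^2_{y'}\tilde v(e,0)e$, where $\tilde v$ is the rescaling at $(\bar y_j,r)$.

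We claim that for each $\epsilon>0$ this vector is $\epsilon$-close to $\Xi$, except on a number of unit intervals of $\log r$ that is bounded in terms of $\epsilon$ alone. Otherwise there are more and more exceptional intervals,. The monotone functions in the definition of stationarity are uniformly bounded. So the pigeonhole principle yields a stationary sequence of exceptional radii, contradicting Proposition \ref{stat}.

Fix $\epsilon$ smaller than half the distance between any two points of $\Xi$. By continuity, the nearest point of $\Xi$ changes only a bounded number of times. Applying the claim with smaller values of $\epsilon$, we see that $\eta$ has finitely many linear pieces, with velocities in $\Xi$.

Let $\xi$ be the right derivative of $\eta_I$ at a time $s_0$, and take $s$ slightly larger than $s_0$. Then $N(\eta(s))$ is the face of $N(\eta(s_0))$ on which $\sum_{i\in I}\gamma_i\xi_i$ is largest. The pigeonhole principle gives stationary times $s_j\to s$. For these times, Proposition \ref{stat} and Lemma \ref{face}(i) produce a point $\gamma\in N(\eta(s))$ with $\gamma_i=1/\xi_i$ for $i\in I$. By the inequality of arithmetic and geometric means, $\gamma$ maximizes $\prod_{i\in I}\gamma_i$ among the points of $N(\eta(s_0))$ with positive factors.

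So $\eta$ obeys the rule of Section \ref{conic}. Since every unit vector $\tau\in\R^n_{\ge0}$ arises in this way, the path exists. We have shown that $-S_j^{-1}Dv(y^j)\to\Phi(\tau)$ for every sequence as above. A diagonal argument shows that $\Phi$ is continuous. It is homogeneous of degree one by definition, and the assertion follows. \qed

\section{Examples}

\begin{exmp}
Let $X=Bl_{p,q}\mathbb P^2$. The polygon has vertices $(-1,-1)$, $(-1,1)$, $(0,1)$, $(1,0)$, $(1,-1)$. Here $R=21/25$, and $\F$ joins $(0,1)$ to $(1,0)$ \cite{Li2}. At the vertex $(-1,-1)$, the polytope $N$ is the segment from $(\frac{21}{25},\frac{17}{25})$ to $(\frac{17}{25},\frac{21}{25})$. Hence
\[
\gamma^*=\big(\tfrac{19}{25},\tfrac{19}{25}\big),\qquad\xi=\big(\tfrac{25}{19},\tfrac{25}{19}\big),\qquad F^*=\F .
\]
The volume density is $(19/25)^2$. A product of two cones with the angles seen along the divisors would have density $(21/25)^2$, so that product is not the local model. For Li's reference metric the model is, up to translation,
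\[
u_Y=\exp\big(\tfrac{19}{50}(x_1+x_2)+\phi(x_1-x_2)\big),
\]
where
\[
\phi''(s)=e^{-2\phi}\big(\cosh\tfrac s2\big)^{-4/25},\qquad\phi'(\pm\infty)=\pm\tfrac{19}{50}.
\]

We now derive \eqref{dp}, for any invariant reference metric. By \eqref{est} and \eqref{limit},
\[
\ell_1\ell_2\asymp|z_1z_2|^{42/25}|z|^{-8/25}.
\]
Since $F^*=\F$, Lemma \ref{face}(i) shows that $x_1-x_2$ is bounded along the diagonal $\ell_1=\ell_2$. So on the diagonal $\ell_i\asymp|z|^{38/25}$. Now decrease $\ell_1$ with $\ell_2$ fixed. Then $x_1$ decreases, while $x_2$ changes by at most $C\int_0^{\ell_2}(s\ell_2)^{-1/2}ds=2C$. In the region $\ell_1\le\ell_2$ we therefore have
\[
\ell_2\asymp|z|^{38/25},\qquad\ell_1\asymp|z_1|^{42/25}|z|^{-4/25}.
\]
The other region is treated in the same way, and Theorem \ref{path}(b) gives \eqref{dp}.
\end{exmp}

\begin{exmp}
Let $P=\{\sum|y_a|\le1\}$. Its barycenter is $0$, so the corresponding Fano variety has a K\"ahler--Einstein metric \cite{BB}. The polytope is not simple along any face of codimension at least three. For $n\ge4$ the variety thus has non-quotient singularities along a set of positive dimension. Theorem \ref{real} gives, on the whole polytope,
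\[
D^2v\asymp\sum_{\epsilon\in\{\pm1\}^n}\frac{\epsilon\otimes\epsilon}{1+\la\epsilon,y\ra}.
\]
\end{exmp}

\begin{exmp}
Let $\Gamma\subset\R^n$ be a pointed rational cone and let $\gamma\in\Gamma^\circ$. Truncate $\Gamma$ to a rational polytope $P$ that contains $\gamma$ in its interior. Let $A$ be the set of vertices of $P-\gamma$, and take $w=\log\sum_Ae^{\la m,x\ra}+\text{const}$. At $\bar y=0$, equation \eqref{coneeq} becomes $\det D^2u_Y=\text{const}\cdot e^{\la\gamma,x\ra}$. The rule for $\xi$ becomes the volume minimization of Martelli--Sparks--Yau \cite{MSY}. So $Y$ is the Ricci-flat toric cone of \cite{FOW,Be}. Theorem \ref{model} shows that every such cone is uniformly equivalent to the explicit metric $g_\Gamma$, however singular its cross-section is.
\end{exmp}

\end{document}
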